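\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{problem}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBp}{Theorem B$'$}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\e{\varepsilon}
\def\PH{{\rm PH}}
\def\CB{{\rm CB}}
\def\Diff{{\rm Diff}}
\def\co{{\bf m}}
\def\dm{\,{\rm d}m}
\def\ddt{\frac{\rm d}{{\rm d}t}\Big|_{t=0}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{$C^r$-Density of non-uniform hyperbolicity for conservative partially hyperbolic diffeomorphisms with 1D-center bundle}
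\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $r\in\mathbb{N}_{\geq2}\cup\{\infty\}$. We show that non-uniform hyperbolicity holds on a $C^r$-open and dense set of conservative partially hyperbolic diffeomorphisms with one-dimensional center bundle. Hence so do the Bernoulli property and exponential mixing. For center bunched diffeomorphisms of any center dimension, we prove that the integrated exponents are $C^1$ functions of parameters, that their critical points are rigid, and that the integrated center exponent is non-zero on a $C^r$-open and dense set.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $d$, $m$ is its normalized volume, and $r\in\mathbb{N}_{\geq2}\cup\{\infty\}$. A diffeomorphism is \emph{conservative} if it preserves $m$. The conservative $C^r$ diffeomorphisms form a Baire space $\Diff^r_m(M)$ in the $C^r$-topology.

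A conservative diffeomorphism is \emph{non-uniformly hyperbolic} if all its Lyapunov exponents are non-zero at $m$-almost every point. Pesin theory \cite{Pe} describes such maps in detail, but it does not tell how common they are. Pesin conjectured a positive answer to the following question, see \cite[Conjecture 1.1]{GT}.

\begin{problem}[{\bf Removing zero exponents}]\label{prob:Pesin}
Is every $f\in\Diff^r_m(M)$, $d\geq2$, a $C^r$-limit of conservative diffeomorphisms whose Lyapunov exponents are all non-zero on a set of positive volume?
\end{problem}

Much of the work on this problem concerns partially hyperbolic maps. Fix positive integers $d_s,d_c,d_u$ with sum $d$. A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ with these dimensions, such that for some $k\geq1$ and all $x\in M$,
\begin{equation}\label{eq:PH}
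\|Df^k|_{E^s_x}\|<\min\{1,\co(Df^k|_{E^c_x})\},\qquad
\max\{1,\|Df^k|_{E^c_x}\|\}<\co(Df^k|_{E^u_x}),
\end{equation}
where $\co(A)=\|A^{-1}\|^{-1}$. These maps form an open subset $\PH^r_m(M)$ of $\Diff^r_m(M)$. For $*=s,c,u$, put
$$
\psi^*_f(x)=\log\big|\det Df|_{E^*_x}\big|,\qquad \Lambda^*(f)=\int_M\psi^*_f\dm .
$$
The \emph{integrated exponent} $\Lambda^*(f)$ is the mean of the sum of the Lyapunov exponents along $E^*$. It is continuous in the $C^1$-topology, and $\Lambda^s+\Lambda^c+\Lambda^u=0$.

M.~Shub and A.~Wilkinson \cite{SW} removed the zero center exponent of a linear map of $\mathbb{T}^3$ by an explicit perturbation. A.~Baraviera and C.~Bonatti \cite{BB} localized their argument and proved that $\Lambda^c\neq0$ is a $C^1$-dense condition. This gives $C^1$-density of non-uniform hyperbolicity when $d_c=1$, see \cite{BMVW}. The perturbation of \cite{BB} has fixed $C^1$ size on a ball whose radius tends to zero, so it is not small in the $C^2$-topology.

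In higher regularity, the known results need additional structure. D.~Ruelle \cite{R2} and D.~Dolgopyat \cite{Do} expanded the exponents at toral automorphisms and at time-one maps of geodesic flows. R.~Saghin, P.~Valenzuela-Henr\'iquez and C.~V\'asquez \cite{SVV} proved that an integrated exponent is differentiable when the H\"older exponents of its bundle and of the complementary bundle add up to more than one. Under stronger regularity assumptions on the bundles, they showed that critical points are non-flat and rigid. Another approach is the invariance principle, which applies to circle fibrations \cite{AVW} and to certain symplectic maps \cite{Ma}. It derives rigidity from the vanishing of the center exponents. However, a zero center exponent also occurs simply as the passage from one sign to the other, for instance among maps of $\mathbb{T}^3$ isotopic to an Anosov automorphism \cite{PT}.

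S.~Gan and Y.~Shi \cite{GS} proved the $C^r$-closing lemma for all partially hyperbolic diffeomorphisms with $d_c=1$. They asked whether the non-uniformly hyperbolic ones are $C^r$-dense in the conservative case \cite[Problem 2]{GS}; the question is also recorded as open in \cite{Ma}. We answer it affirmatively. This solves Problem \ref{prob:Pesin} in this class, with full volume in place of positive volume.

\begin{thmA}
Let $r\in\mathbb{N}_{\geq2}\cup\{\infty\}$ and $d_c=1$. There is a $C^1$-open and $C^r$-dense subset of $\PH^r_m(M)$ whose elements are ergodic and non-uniformly hyperbolic.
\end{thmA}

The theorem covers all conservative partially hyperbolic diffeomorphisms of $3$-manifolds. Together with a theorem of J.~Yang \cite{Y}, it gives strong statistical properties on the same set.

\begin{corollary}\label{cor:mixing}
The diffeomorphisms in the set of Theorem A are Bernoulli, and have exponential decay of correlations for H\"older observables.
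\end{corollary}

Our method also works in higher center dimension. Following K.~Burns and A.~Wilkinson \cite{BW}, we call $f$ \emph{center bunched} if, for some continuous Riemannian metric, \eqref{eq:PH} holds with $k=1$ and
\begin{equation}\label{eq:CB}
\frac{\|Df|_{E^c_x}\|}{\co(Df|_{E^c_x})}<\min\left\{\|Df|_{E^s_x}\|^{-1},\ \co(Df|_{E^u_x})\right\},\qquad\forall x\in M.
\end{equation}
These maps form a $C^1$-open subset $\CB^r_m(M)$ of $\PH^r_m(M)$. When $d_c=1$ the two sets coincide, because adapted metrics exist \cite{Go}.

\begin{thmB}
Let $r\in\mathbb{N}_{\geq2}\cup\{\infty\}$. In every center dimension, the set of $f$ with $\Lambda^c(f)\neq0$ is $C^1$-open and $C^r$-dense in $\CB^r_m(M)$.
\end{thmB}

We deduce this from the stronger statement that the stable and unstable exponents can be moved independently. We write $X_t$ for the flow of a vector field $X$.

\begin{thmBp}
For every $f$ in a $C^r$-open and dense subset of $\CB^r_m(M)$, there are divergence-free $C^\infty$ vector fields $X^1,X^2$ such that
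$$
(t_1,t_2)\longmapsto(\Lambda^s,\Lambda^u)(X^1_{t_1}\circ X^2_{t_2}\circ f)
$$
is a local $C^1$ diffeomorphism at $0\in\RR^2$.
\end{thmBp}

The main tool is the next theorem. It assumes neither ergodicity, nor accessibility, nor dynamical coherence. A function is \emph{H\"older cohomologous to a constant} if it equals $h\circ f-h+c$ with $h$ H\"older continuous and $c\in\RR$.

\begin{thmC}
\begin{enumerate}
\item Let $(f_\tau)$ be a family in $\CB^2_m(M)$, indexed by an open subset of $\RR^k$, such that $(\tau,x)\mapsto f_\tau(x)$ is $C^2$. Then $\tau\mapsto\Lambda^*(f_\tau)$ is $C^1$ for $*=s,c,u$.
\item Let $f\in\CB^2_m(M)$ and $a,b\in\RR$. Assume that
$$
\ddt(a\Lambda^s+b\Lambda^u)(X_t\circ f)=0
$$
for every divergence-free $C^\infty$ vector field $X$. Then $a\psi^s_f+b\psi^u_f$ is H\"older cohomologous to a constant.
\end{enumerate}
\end{thmC}

\begin{corollary}\label{cor:dichotomy}
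Let $d_c=1$ and $f\in\PH^2_m(M)$ with $\Lambda^c(f)=0$. Then $Df$ preserves a H\"older continuous norm on $E^c$, or there is a divergence-free $C^\infty$ vector field $X$ such that $t\mapsto\Lambda^c(X_t\circ f)$ has non-zero derivative at $t=0$.
\end{corollary}

\begin{remark}
One hyperbolic periodic point excludes the first case of Corollary \ref{cor:dichotomy}. So when $d_c=1$, the closing lemma of \cite{GS} offers a way to pass from Theorem C to Theorem A. We give a different argument, which needs no periodic points and works for every $d_c$.
\end{remark}

The proof has three steps. First, we approximate $E^u$ by the $N$-th image of a smooth plane field, and differentiate the corresponding exponent. To keep the past orbit from moving too fast, we slide the base point along an approximate stable direction and integrate by parts. This idea comes from the response theory of SRB measures \cite{R1,Do}, where convergence is obtained from decay of correlations. Here it comes from the contraction of the graph transform. The only loss is the backward expansion of $E^c$, and \eqref{eq:CB} absorbs it.

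Second, the resulting derivative is defined on all vector fields, conservative or not, and it is a distributional $1$-form of order less than one. Evaluating it on non-conservative changes of coordinates gives a cohomological equation for the differential of $\psi^u_f$. At a critical point the form is exact, and its primitive is the H\"older function required in Theorem C.

Third, such a primitive forces any two orbit segments with exponentially close endpoints to have almost equal Birkhoff sums. We find such segments by the pigeonhole principle, and separate their sums by a $C^\infty$-small perturbation.

When $d_c>1$, we control only the sum of the center exponents. The following questions are left open.

\begin{problem}
Does Theorem B hold without center bunching? Is non-uniform hyperbolicity $C^r$-dense in $\CB^r_m(M)$ when $d_c=2$?
\end{problem}

\section{Preliminaries and proof of main theorems}

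We recall the known facts that we use. We then state three results, Theorems \ref{thm:response}, \ref{thm:potential} and \ref{thm:meagre}, and derive from them the statements of the introduction.

\subsection{Preliminaries}

Let $\mathcal{X}^k(M)$ be the space of $C^k$ vector fields and $\nabla$ the Levi-Civita connection, so that $\dv X=\tr\nabla X$. Put
$$
\|X\|_{L^1}=\int|X|\dm,\qquad \|X\|_{W^{1,1}}=\int(|X|+|\nabla X|)\dm.
$$
We write $g_*$ for the push-forward of vector fields, plane fields and fields of endomorphisms, and $\nabla^2g$ for the covariant derivative of $Dg$. If $g\in\Diff^2_m(M)$ and $X\in\mathcal{X}^1(M)$, then
\begin{equation}\label{eq:div}
\dv(g_*X)=(\dv X)\circ g^{-1}.
\end{equation}

The next lemma collects classical facts, see \cite{BP,HPS,BW}. Its last item follows from the absolute continuity, with bounded densities, of the strong unstable foliation.

\begin{lemma}\label{lem:classical}
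Let $f\in\PH^2_m(M)$.
\begin{enumerate}
\item The bundles $E^*_g$ vary continuously with $g$ in the $C^1$-topology. They are H\"older continuous, with exponent and constant uniform for $g$ in a $C^2$-neighborhood of $f$.
\item There are a smooth Riemannian metric with distance $\dist$, and constants $\lambda\in(0,1)$ and $\e_1>0$, with the following property. Call a ball of radius $\e_1$ in a strong unstable leaf a \emph{plaque}. If $z,z'$ lie in one plaque, then their distance in the leaf is at most $2\dist(z,z')$, and
$$
\dist(f^{-q}z,f^{-q}z')\leq\lambda^q\dist(z,z'),\qquad\forall q\geq1.
$$
\item There is $C>0$ such that any Borel set meeting every plaque in a set of diameter at most $\delta$ has volume at most $C\delta$.
\end{enumerate}
\end{lemma}

Let $e^{v(x)}$ be the volume of the parallelepiped spanned by orthonormal bases of $E^s_x$, $E^c_x$ and $E^u_x$. Then $v$ is H\"older continuous, and $|\det Df|=1$ gives
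\begin{equation}\label{eq:sum}
\psi^s_f+\psi^c_f+\psi^u_f=v-v\circ f.
\end{equation}

Recall that $f$ is \emph{accessible} if any two points are joined by finitely many arcs, each lying in a strong stable or a strong unstable leaf.

\begin{theorem}\label{thm:known}
Let $d_c=1$.
\begin{enumerate}
\item {\rm(\cite{Di,HHU})} The accessible diffeomorphisms form a $C^1$-open and $C^r$-dense subset of $\PH^r_m(M)$.
\item {\rm(\cite{BW,HHU})} Every accessible $f\in\PH^2_m(M)$ is ergodic.
\item {\rm(\cite[Theorem A]{Y})} If moreover $\Lambda^c(f)\neq0$, then $(f,m)$ is Bernoulli and has exponential decay of correlations for H\"older observables.
\end{enumerate}
\end{theorem}

\subsection{Proof of main theorems}

\begin{definition}
A \emph{path through $g$} is a family of diffeomorphisms $(g_t)_{|t|<t_0}$, not necessarily conservative, such that $g_0=g$ and $(t,x)\mapsto g_t(x)$ is $C^2$. Its \emph{velocity} is $X=(\partial_tg_t|_{t=0})\circ g^{-1}\in\mathcal{X}^1(M)$.
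\end{definition}

\begin{theorem}\label{thm:response}
Let $f\in\CB^2_m(M)$. There are an open neighborhood $\mathcal V$ of $f$ in $\CB^2_m(M)$, constants $C>0$ and $\theta\in(0,1)$, and linear functionals $L^s_g,L^u_g$ on $\mathcal{X}^1(M)$ for $g\in\mathcal V$, such that for $*=s,u$:
\begin{enumerate}
\item The map $(g,X)\mapsto L^*_g(X)$ is continuous on $\mathcal V\times\mathcal{X}^1(M)$, and $L=L^*_g$ satisfies
\begin{equation}\label{eq:order}
|L(X)|\leq C\,\|X\|_{L^1}^{\theta}\,\|X\|_{W^{1,1}}^{1-\theta},\qquad\forall X\in\mathcal{X}^1(M).
\end{equation}
\item For every path of conservative diffeomorphisms through $g$ with velocity $X$,
$$
\ddt\Lambda^*(g_t)=L^*_g(X).
$$
\item For every $Y\in\mathcal{X}^\infty(M)$,
$$
L^u_g(Y-g_*Y)=\int\psi^u_g\,\dv Y\dm,\qquad
L^s_g(Y-g_*Y)=\int(\psi^s_g\circ g^{-1})\,\dv Y\dm.
$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:potential}
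Let $L$ be a linear functional on $\mathcal{X}^1(M)$ which satisfies \eqref{eq:order} and vanishes on divergence-free $C^\infty$ vector fields. Then there is a $\theta$-H\"older function $h$ such that $L(X)=\int h\,\dv X\dm$ for all $X\in\mathcal{X}^1(M)$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem C}]
By item 2 of Theorem \ref{thm:response}, for $*=s,u$ the partial derivatives of $\Lambda^*(f_\tau)$ exist and equal $L^*_{f_\tau}\big((\partial_{\tau_i}f_\tau)\circ f_\tau^{-1}\big)$. They are continuous by item 1. As $\Lambda^c=-\Lambda^s-\Lambda^u$, the first assertion follows.

For the second, apply Theorem \ref{thm:potential} to $L=aL^s_f+bL^u_f$. By item 3 of Theorem \ref{thm:response} and \eqref{eq:div}, every $Y\in\mathcal{X}^\infty(M)$ satisfies
$$
\int(a\,\psi^s_f\circ f^{-1}+b\,\psi^u_f)\dv Y\dm=L(Y-f_*Y)=\int(h-h\circ f)\dv Y\dm .
$$
Every smooth function with zero mean is a divergence. So $a\,\psi^s_f\circ f^{-1}+b\,\psi^u_f$ differs from $h-h\circ f$ by a constant. Finally, $\psi^s_f-\psi^s_f\circ f^{-1}$ is the coboundary of the H\"older function $\psi^s_f\circ f^{-1}$.
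\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:dichotomy}}]
Suppose that the derivative vanishes for every $X$. Theorem C with $a=b=-1$ and \eqref{eq:sum} give $\psi^c_f=h\circ f-h+c$ with $h$ H\"older continuous. Integrating, $c=\Lambda^c(f)=0$. So the norm $e^{-h}|\cdot|$ on $E^c$ is invariant.
\end{proof}

The third result says that the conclusion of item 2 of Theorem C is exceptional.

\begin{theorem}\label{thm:meagre}
Let $\mathcal R$ be the set of $g\in\PH^r_m(M)$ such that $a\psi^s_g+b\psi^u_g$ is H\"older cohomologous to a constant for some $(a,b)\neq(0,0)$. Then $\mathcal R$ is meagre in $\PH^r_m(M)$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorems B$'$ and B}]
Let $\mathcal O$ be the set of $f\in\CB^r_m(M)$ for which the linear map
$$
X\longmapsto\ddt(\Lambda^s,\Lambda^u)(X_t\circ f)=\big(L^s_f(X),L^u_f(X)\big)
$$
sends the divergence-free $C^\infty$ vector fields onto $\RR^2$. It is open by item 1 of Theorem \ref{thm:response}. By Theorem C its complement lies in $\mathcal R$. So $\mathcal O$ is dense, by Theorem \ref{thm:meagre} and the Baire property. For $f\in\mathcal O$, choose $X^1,X^2$ with linearly independent images. Item 1 of Theorem C and the inverse function theorem give Theorem B$'$.

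For $f\in\mathcal O$ there is also a divergence-free $X$ with $L^s_f(X)+L^u_f(X)\neq0$. Then $\Lambda^c(X_t\circ f)\neq0$ for all small $t\neq0$. So $\{\Lambda^c\neq0\}$ is $C^r$-dense. It is $C^1$-open by the continuity of $\Lambda^c$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem A and Corollary \ref{cor:mixing}}]
Since $d_c=1$, we have $\CB^r_m(M)=\PH^r_m(M)$. By Theorems B and \ref{thm:known}, the accessible diffeomorphisms with $\Lambda^c\neq0$ form a $C^1$-open and $C^r$-dense set. Each $f$ in this set is ergodic, so its center exponent equals $\Lambda^c(f)\neq0$ almost everywhere. The other exponents are non-zero by \eqref{eq:PH}. The corollary is item 3 of Theorem \ref{thm:known}.
\end{proof}

\noindent{\bf Organization of the paper:} Section \ref{sec:response} contains the main estimate and proves Theorem \ref{thm:response}. Theorems \ref{thm:potential} and \ref{thm:meagre} are proved in Sections \ref{sec:potential} and \ref{sec:twin}. These three sections are independent of one another.

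\section{Linear response of integrated exponents}\label{sec:response}

This section proves Theorem \ref{thm:response}. We treat $\Lambda^u$, and pass to the inverse map at the end. The plan is as follows.
\begin{itemize}
\item We approximate $\Lambda^u$ by finite-time functionals $G_N$, and give a crude bound for their derivatives in terms of $\|X\|_{L^1}$ (Lemma \ref{lem:crude}).
\item We estimate the divergence of the projections onto approximate stable bundles (Lemma \ref{lem:projection}).
\item We deduce that the derivatives of $G_N$ converge exponentially fast, with a bound in terms of $\|X\|_{W^{1,1}}$ (Proposition \ref{prop:main}).
\item We compute the limit on paths of conjugate maps (Lemma \ref{lem:conjugacy}).
\end{itemize}

\subsection{Finite-time approximations}

Fix $f\in\CB^2_m(M)$ with splitting $E^s\oplus E^c\oplus E^u$, and write $E^{cs}=E^s\oplus E^c$, $E^{cu}=E^c\oplus E^u$. Let $|\cdot|_*$ be a continuous metric as in the definition of center bunching. We may assume that it makes the three bundles orthogonal. It serves only to measure rates: determinants, orthogonal projections and $\nabla$ always refer to the original metric of $M$.

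By \eqref{eq:PH} and \eqref{eq:CB}, there are continuous functions $\kappa,\gamma$ and a constant $\sigma<1$ such that, in the metric $|\cdot|_*$,
\begin{equation}\label{eq:rates}
\kappa(x)>\frac{\|Df|_{E^c_x}\|}{\co(Df|_{E^u_x})},\qquad
\gamma(x)>\max\left\{1,\frac1{\co(Df|_{E^c_x})}\right\},\qquad
\kappa(x)\gamma(x)\leq\sigma .
\end{equation}
This is the only use of center bunching.

Let $\mathcal C^s,\mathcal C^{cu},\mathcal C^u$ be the closed cone fields of a small aperture $\e$ around $E^s,E^{cu},E^u$. The $d_u$-planes in $\mathcal C^u_x$ are the graphs of the linear maps $U:E^u_x\to E^{cs}_x$ with $\|U\|_*\leq\e$. A linear map $A:T_xM\to T_yM$, written in blocks with respect to $E^u\oplus E^{cs}$, acts on graphs by
$$
\Gamma(A,U)=(A_{21}+A_{22}U)(A_{11}+A_{12}U)^{-1}.
$$
If $\e$ is small, then by compactness every $g$ which is $C^1$-close to $f$ has the following properties.
\begin{itemize}
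\item[(C1)] $Dg$ preserves $\mathcal C^u$ and $\mathcal C^{cu}$, $Dg^{-1}$ preserves $\mathcal C^s$, and $E^u_g\subset\mathcal C^u$.
\item[(C2)] $|Dg\,w|_*\leq|w|_*$ for $w\in\mathcal C^s_x$, and $|w|_*\leq\gamma(x)|Dg\,w|_*$ for $w\in\mathcal C^{cu}_x$.
\item[(C3)] At every point $(Dg(x),U)$ with $\|U\|_*\leq\e$, we have $\|\partial_U\Gamma\|_*\leq\kappa(x)$, and the first and second derivatives of $\Gamma$ are uniformly bounded.
\end{itemize}

Let $\mathcal V\subset\CB^2_m(M)$ be an open neighborhood of $f$ on which (C1)--(C3) hold and the $C^2$ norms of $g$ and $g^{-1}$ are bounded. Fix $C^\infty$ plane fields $H,K,F$ in the interiors of $\mathcal C^s,\mathcal C^{cu},\mathcal C^u$, of dimensions $d_s$, $d_c+d_u$, $d_u$ respectively. Below, $C$ denotes constants that depend only on these choices.

For a diffeomorphism $g$ and $N\geq0$, put
$$
F_{g,N}=g^N_*F,\qquad \psi_{g,N}(x)=\log\big|\det Dg|_{F_{g,N}(x)}\big|,\qquad G_N(g)=\int\psi_{g,N}\dm .
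$$
For $g\in\mathcal V$, (C1) and (C3) show that $F_{g,N}\to E^u_g$ uniformly, so $G_N(g)\to\Lambda^u(g)$. We denote by $p_N$ the field of orthogonal projections onto $F_{g,N}$.

For a $C^1$ field $q$ of endomorphisms of $TM$, define
\begin{equation}\label{eq:alpha}
\alpha_q(Y)=\dv(qY)-\tr(q\circ\nabla Y)=\tr\big(w\mapsto(\nabla_wq)Y\big).
\end{equation}
The last expression shows that $\alpha_q$ is a continuous $1$-form with $|\alpha_q|\leq C|\nabla q|$.

We now fix notation for varying an orbit segment. Let $g\in\mathcal V$, and let $(g_t)$ be a path through $g$ with velocity $X$. The function $(t,x)\mapsto\psi_{g_t,N}(x)$ is $C^1$. Given a smooth curve $x(t)$ with $x(0)=x$, put
$$
x_k(t)=g_t^{k-N}(x(t)),\qquad x_k=x_k(0),\qquad \xi_k=x_k'(0),\qquad 0\leq k\leq N+1 .
$$
The vectors $\xi_k$ are determined by
\begin{equation}\label{eq:xi}
\xi_N=x'(0),\qquad \xi_{k+1}=Dg\,\xi_k+X(x_{k+1}).
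\end{equation}
Identify $T_{x_k(t)}M$ with $T_{x_k}M$ by parallel transport along $x_k(t)$. Then $Dg_t(x_k(t))$ becomes a linear map $A_k(t):T_{x_k}M\to T_{x_{k+1}}M$. Writing a dot for the derivative at $t=0$, we have
\begin{equation}\label{eq:Adot}
\dot A_k=\nabla^2g(\xi_k,\cdot)+\nabla X(x_{k+1})\circ Dg(x_k),\qquad 0\leq k\leq N.
\end{equation}

\begin{lemma}\label{lem:crude}
There is $C_1>1$ with the following property. For every $g\in\mathcal V$ and $N\geq0$ there is a continuous $1$-form $\beta_{g,N}$, depending continuously on $g$, such that $\|\beta_{g,N}\|_{C^0}\leq C_1^{N+1}$ and, for every path through $g$ with velocity $X$,
$$
\ddt G_N(g_t)=\int\beta_{g,N}(X)\dm=:L_{g,N}(X).
$$
\end{lemma}

\begin{proof}
Take the constant curve $x(t)=x$, so that $\xi_k=-\sum_{j=k+1}^NDg^{k-j}X(x_j)$ for $k\leq N$. We have $\psi_{g_t,N}(x)=J_{N+1}(t)-J_N(t)$, where
$$
J_n(t)=\log\big|\det\big(A_{n-1}(t)\cdots A_0(t)\big)|_{F(x_0(t))}\big|.
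$$
If $p$ is the orthogonal projection onto a plane $E$, then $\log|\det(I+tS)|_E|$ has derivative $\tr(pS)$ at $t=0$. Put $q_{n,k}=g_*^{k-n}p_n$. The product rule and \eqref{eq:Adot} give
$$
\dot J_n=\tr\big(q_{n,0}(x_0)\,\nabla_{\xi_0}p_0\big)
+\sum_{k=1}^n\tr\Big(q_{n,k}(x_k)\big[\nabla X(x_k)+\nabla^2g(\xi_{k-1},Dg^{-1}\,\cdot\,)\big]\Big).
$$
For $0\leq k\leq n\leq N+1$, the field $q_{n,k}$ is $C^1$, with norm at most $C^{N+1}$ by the chain rule. So $\partial_t\psi_{g_t,N}(x)|_{t=0}$ is a sum of terms $\pm\tr(q_{n,k}\nabla X)(x_k)$, and of terms linear in some $X(x_j)$ with continuous coefficients of size at most $C^{N+1}$.

Integrate in $x$. Since $g$ preserves $m$, we may use $x_k$ or $x_j$ as the variable of integration in each term. By \eqref{eq:alpha}, $\int\tr(q\nabla X)\dm=-\int\alpha_q(X)\dm$. This gives $\beta_{g,N}$ and its bound. All the coefficients are continuous expressions in the $2$-jets of $g^{\pm1}$ along finite orbit segments, so $\beta_{g,N}$ depends continuously on $g\in\mathcal V$.
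\end{proof}

\subsection{Divergence of approximate stable projections}

Fix $g\in\mathcal V$ and $N\geq1$. For $x\in M$ and $x_k=g^{k-N}(x)$, put
$$
\kappa_N(x)=\prod_{k=0}^{N-1}\kappa(x_k),\qquad\gamma_N(x)=\prod_{k=0}^{N-1}\gamma(x_k),
\qquad\text{so that}\quad\kappa_N\gamma_N\leq\sigma^N .
$$
For $0\leq j\leq N$, let $H_j=g_*^{j-N}H\subset\mathcal C^s$ and $K_j=g_*^jK\subset\mathcal C^{cu}$. Let $\pi_j$ be the field of projections onto $H_j$ along $K_j$. It is $C^1$, and it satisfies $\|\pi_j\|_{C^0}\leq C$ and $\pi_{j+1}=g_*\pi_j$. By (C2) and $\gamma\geq1$,
\begin{equation}\label{eq:growth}
\begin{aligned}
|Dg^{k-j}w|&\leq C|w| &&\text{for } w\in H_j(x_j),\ j\leq k\leq N,\\
|Dg^{k-j}w|&\leq C\gamma_N(x)|w| &&\text{for } w\in K_j(x_j),\ 0\leq k\leq j .
\end{aligned}
\end{equation}

The full derivative of $\pi_j$ may be far larger than $\gamma_N$. Its divergence is much smaller, because $g$ is conservative.

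\begin{lemma}\label{lem:projection}
For every $x\in M$ and $0\leq j\leq N$, we have $|\alpha_{\pi_j}(x_j)|\leq CN\gamma_N(x)$.
\end{lemma}

\begin{proof}
Write $\alpha_k=\alpha_{\pi_k}$. Let $Y\in\mathcal{X}^1(M)$ and $Y'=g_*Y$. By \eqref{eq:div}, $\dv(\pi_{k+1}Y')\circ g=\dv(\pi_kY)$. Differentiating $Y'\circ g=Dg\,Y$ gives $\nabla Y'\circ Dg=Dg\circ\nabla Y+\nabla^2g(\cdot,Y)$. Hence
$$
\tr(\pi_{k+1}\nabla Y')\circ g=\tr(\pi_k\nabla Y)+\tr\big(\pi_k\,Dg^{-1}\nabla^2g(\cdot,Y)\big).
$$
Subtracting the two identities, we obtain
\begin{equation}\label{eq:pseudo}
|\alpha_{k+1}(Dg\,w)-\alpha_k(w)|\leq C|w|,\qquad\forall w\in TM,\quad 0\leq k<N .
\end{equation}

A vector $w\in H=H_N$ extends to a smooth section $Y$ of $H$ with $|\nabla Y|\leq C|w|$. As $\pi_NY=Y$, the first expression in \eqref{eq:alpha} gives $|\alpha_N(w)|\leq C|w|$. In the same way, $|\alpha_0(w)|\leq C|w|$ for $w\in K=K_0$, since $\pi_0Y=0$ for sections $Y$ of $K$.

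Now apply \eqref{eq:pseudo} from time $j$ up to time $N$ if $w\in H_j(x_j)$, and from time $j$ down to time $0$ if $w\in K_j(x_j)$. We get, respectively,
$$
|\alpha_j(w)|\leq C\sum_{k=j}^N|Dg^{k-j}w|,\qquad\quad
|\alpha_j(w)|\leq C\sum_{k=0}^j|Dg^{k-j}w| .
$$
The lemma follows from \eqref{eq:growth} and $\|\pi_j\|_{C^0}\leq C$.
\end{proof}

\subsection{Exponential convergence of the derivatives}

The following proposition is the key estimate of the paper. The vector field in it need not be divergence-free.

\begin{proposition}\label{prop:main}
For every $g\in\mathcal V$, $N\geq1$ and $X\in\mathcal{X}^1(M)$,
$$
|L_{g,N}(X)-L_{g,N-1}(X)|\leq CN^2\sigma^N\|X\|_{W^{1,1}} .
$$
\end{proposition}

\begin{proof}
By density we may assume that $X$ is $C^\infty$. Take $g_t=X_t\circ g$, and put $\phi_t=\psi_{g_t,N}-\psi_{g_t,N-1}$. We have to estimate $\int\partial_t\phi_t|_{t=0}\dm$. Consider the $C^1$ vector field and the function
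$$
V=\sum_{j=1}^Ng_*^{N-j}(\pi_jX),\qquad\quad
B(x)=\gamma_N(x)\sum_{k=1}^{N+1}(|X|+|\nabla X|)(x_k).
$$
Since $\int\dv(\phi_0V)\dm=0$, we have
\begin{equation}\label{eq:parts}
\int\partial_t\phi_t|_{t=0}\dm=\int\big(\partial_t\phi_t|_{t=0}+{\rm d}\phi_0(V)\big)\dm+\int\phi_0\,\dv V\dm .
\end{equation}
By \eqref{eq:div}, \eqref{eq:alpha} and Lemma \ref{lem:projection},
\begin{equation}\label{eq:divV}
|\dv V(x)|\leq\sum_{j=1}^N|\dv(\pi_jX)(x_j)|\leq CNB(x).
\end{equation}

\begin{claim}\label{claim:phi}
At every point of $M$, we have $|\phi_0|\leq C\kappa_N$ and $\big|\partial_t\phi_t|_{t=0}+{\rm d}\phi_0(V)\big|\leq CN\kappa_NB$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $x$, write $B=B(x)$, and take a curve $x(t)$ with $x(0)=x$ and $x'(0)=V(x)$. The second quantity is the derivative of $\phi_t(x(t))$ at $t=0$. The solution of \eqref{eq:xi} is
$$
\xi_k=\sum_{j=1}^kDg^{k-j}\pi_jX(x_j)-\sum_{j=k+1}^NDg^{k-j}(I-\pi_j)X(x_j),\qquad0\leq k\leq N,
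$$
as one checks by substitution. By \eqref{eq:growth} and \eqref{eq:Adot},
$$
|\xi_k|\leq CB,\qquad\|\dot A_k\|\leq CB,\qquad 0\leq k\leq N .
$$

After parallel transport to $T_{x_k}M$, and for small $t$, the planes $F_{g_t,k}(x_k(t))$ and $F_{g_t,k-1}(x_k(t))$ are the graphs of linear maps $U_k(t)$ and $W_k(t)$ from $E^u_{x_k}$ to $E^{cs}_{x_k}$. Here $k\geq0$ for $U_k$, and $k\geq1$ for $W_k$. Both sequences satisfy the same recursion:
$$
U_{k+1}=\Gamma(A_k,U_k),\qquad W_{k+1}=\Gamma(A_k,W_k).
$$
The initial terms $U_0(t)$ and $W_1(t)$ represent the smooth field $F$ at $x_0(t)$ and $x_1(t)$. So $\|\dot U_0\|_*,\|\dot W_1\|_*\leq CB$. By (C3), $\|\dot U_{k+1}\|_*\leq\sigma\|\dot U_k\|_*+CB$, and likewise for $W_k$. Therefore $\|\dot U_k\|_*,\|\dot W_k\|_*\leq CB$ for $1\leq k\leq N$.

Let $\Delta_k=U_k-W_k$. At $t=0$, (C3) gives
$$
\|\Delta_k\|_*\leq2\e\,\kappa(x_1)\cdots\kappa(x_{k-1}).
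$$
Differentiating the two recursions and subtracting, we find
\begin{align*}
\dot\Delta_{k+1}=\partial_U\Gamma(A_k,U_k)\dot\Delta_k
&+\big[\partial_U\Gamma(A_k,U_k)-\partial_U\Gamma(A_k,W_k)\big]\dot W_k\\
&+\big[\partial_A\Gamma(A_k,U_k)-\partial_A\Gamma(A_k,W_k)\big]\dot A_k .
\end{align*}
Thus $\|\dot\Delta_{k+1}\|_*\leq\kappa(x_k)\|\dot\Delta_k\|_*+CB\|\Delta_k\|_*$. Divide by $\kappa(x_1)\cdots\kappa(x_k)$ and sum over $k$. Since $\kappa$ is bounded away from zero, we obtain
$$
\|\Delta_N\|_*\leq C\kappa_N(x),\qquad\|\dot\Delta_N\|_*\leq CN\kappa_N(x)B .
$$

Finally, let $\ell(A,U)=\log|\det A|_{{\rm Graph}(U)}|$. Its first and second derivatives are uniformly bounded at the points considered in (C3). Parallel transport is an isometry, so
$$
\phi_t(x(t))=\ell(A_N(t),U_N(t))-\ell(A_N(t),W_N(t)).
$$
At $t=0$ this is at most $C\|\Delta_N\|_*$ in absolute value. The same subtraction as above bounds its derivative by $C\|\dot\Delta_N\|_*+CB\|\Delta_N\|_*$. The claim follows.
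\end{proof}

By the claim and \eqref{eq:divV}, both integrands on the right of \eqref{eq:parts} are bounded by
$$
CN\kappa_N(x)B(x)\leq CN\sigma^N\sum_{k=1}^{N+1}(|X|+|\nabla X|)(g^{k-N}x).
$$
Each term of the last sum has integral $\|X\|_{W^{1,1}}$, which proves the proposition.
\end{proof}

For $g\in\mathcal V$ we can now define $L^u_g=\lim_{N\to\infty}L_{g,N}$.

\subsection{Response to changes of coordinates}

\begin{lemma}\label{lem:conjugacy}
For every $g\in\mathcal V$ and $Y\in\mathcal{X}^\infty(M)$, we have $L^u_g(Y-g_*Y)=\int\psi^u_g\,\dv Y\dm$.
\end{lemma}

\begin{proof}
The path $g_t=Y_t\circ g\circ Y_{-t}$ has velocity $Y-g_*Y$. Put $E^t_N=g^N_*(Y_{-t})_*F$, so that $F_{g_t,N}=(Y_t)_*E^t_N$ and $E^0_N=F_{g,N}$. For a $d_u$-plane $E$, let $j_t(E)=\log|\det DY_t|_E|$. From $Dg_t\circ DY_t=DY_t\circ Dg$ we get
$$
\psi_{g_t,N}(Y_t(x))=\log\big|\det Dg|_{E^t_N(x)}\big|+j_t\big(E^t_{N+1}(g(x))\big)-j_t\big(E^t_N(x)\big).
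$$
Multiply by $|\det DY_t(x)|$ and integrate. The left side becomes $G_N(g_t)$. Now differentiate at $t=0$. Since $j_0\equiv0$, the motion of the planes does not contribute to the last two terms. Using the $g$-invariance of $m$, we obtain
\begin{align*}
L_{g,N}(Y-g_*Y)=\int\psi_{g,N}\,\dv Y\dm
&+\int\partial_t\big|_{t=0}\log\big|\det Dg|_{E^t_N}\big|\dm\\
&+\int\tr\big((p_{N+1}-p_N)\nabla Y\big)\dm .
\end{align*}
In the second integral the map $g$ is fixed and only the initial plane field moves. So this integral is $O(\sigma^N)$ by (C3). The third integral tends to zero because $p_N$ converges uniformly. Letting $N\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:response}}]
Fix $\sigma_1\in(\sigma,1)$. By Proposition \ref{prop:main},
\begin{equation}\label{eq:tail}
|L^u_g(X)-L_{g,N}(X)|\leq C\sigma_1^N\|X\|_{W^{1,1}},\qquad\forall g\in\mathcal V,\ N\geq0 .
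\end{equation}
Together with Lemma \ref{lem:crude}, this shows that $(g,X)\mapsto L^u_g(X)$ is continuous, and that
$$
|L^u_g(X)|\leq C_1^{N+1}\|X\|_{L^1}+C\sigma_1^N\|X\|_{W^{1,1}},\qquad\forall N\geq0.
$$
For $X\neq0$, take the largest $N\geq0$ with $(C_1/\sigma_1)^N\leq\|X\|_{W^{1,1}}/\|X\|_{L^1}$. This gives \eqref{eq:order} with $\theta=\log(1/\sigma_1)/\log(C_1/\sigma_1)$, and proves item 1 for $*=u$.

Let $(g_t)$ be a conservative path through $g$. For small $t$ we have $g_t\in\mathcal V$, and the velocity $X^{(t)}=(\partial_tg_t)\circ g_t^{-1}$ varies continuously in $\mathcal{X}^1(M)$. By Lemma \ref{lem:crude},
$$
G_N(g_t)-G_N(g)=\int_0^tL_{g_\tau,N}(X^{(\tau)})\,{\rm d}\tau .
$$
By \eqref{eq:tail} we may let $N\to\infty$. The limit integrand is continuous in $\tau$, so item 2 follows. Item 3 is Lemma \ref{lem:conjugacy}.

For $*=s$, note that $f^{-1}$ is center bunched, with $d_s$ and $d_u$ exchanged. Shrinking $\mathcal V$ and $\theta$ if necessary, apply the above to $f^{-1}$ and define
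$$
L^s_g(X)=L^u_{g^{-1}}(g^{-1}_*X).
$$
The operator $g^{-1}_*$ is uniformly bounded for both norms in \eqref{eq:order}, and $g^{-1}_*X$ depends continuously on $(g,X)$. So item 1 holds. We have $\psi^u_{g^{-1}}=-\psi^s_g\circ g^{-1}$ and $\Lambda^s(g)=-\Lambda^u(g^{-1})$, and the path $(g_t^{-1})$ has velocity $-g^{-1}_*X$. This gives item 2. Finally,
$$
L^s_g(Y-g_*Y)=-L^u_{g^{-1}}(Y-g^{-1}_*Y)=\int(\psi^s_g\circ g^{-1})\,\dv Y\dm ,
$$
which is item 3.
\end{proof}

\section{H\"older primitives}\label{sec:potential}

Here we prove Theorem \ref{thm:potential}. The primitive exists as a distribution, and \eqref{eq:order} makes its mollifications converge uniformly.

\begin{proof}[{\bf Proof of Theorem \ref{thm:potential}}]
For $\rho\in C^\infty(M)$, let $u_\rho$ be the zero-mean solution of $\dv\nabla u_\rho=\rho-\int\rho\dm$. Then $T(\rho)=L(\nabla u_\rho)$ defines a distribution on $M$. For $X\in\mathcal{X}^\infty(M)$, the field $X-\nabla u_{\dv X}$ is divergence-free, so
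\begin{equation}\label{eq:T}
L(X)=T(\dv X).
\end{equation}

Every point of $M$ lies in a smooth chart in which $m$ is the Lebesgue measure of $\RR^d$. We work in such a chart, with $x$ in a relatively compact ball. Let $\chi\in C_c^\infty(\RR^d)$ have integral one. For small $\delta>0$, put
$$
\chi_{x,\delta}(y)=\delta^{-d}\chi\Big(\frac{y-x}{\delta}\Big),\qquad h_\delta(x)=T(\chi_{x,\delta}).
$$
The function $h_\delta(x)$ is smooth in $(x,\delta)$, and $h_\delta\to T$ as distributions when $\delta\to0$. We have
$$
\partial_{x_i}\chi_{x,\delta}=-\dv_y(\chi_{x,\delta}\,e_i),\qquad
\partial_\delta\chi_{x,\delta}=-\dv_y\Big(\chi_{x,\delta}\,\frac{y-x}{\delta}\Big).
$$
The vector fields in these formulas have $L^1$ norm at most $C$, and $W^{1,1}$ norm at most $C/\delta$. By \eqref{eq:T} and \eqref{eq:order},
$$
|\nabla h_\delta(x)|+|\partial_\delta h_\delta(x)|\leq C\delta^{\theta-1}.
$$
So $h_\delta$ converges uniformly to a function $h$, with $|h-h_\delta|\leq C\delta^\theta$. Taking $\delta=|x-x'|$ gives $|h(x)-h(x')|\leq C|x-x'|^\theta$ for nearby points $x,x'$.

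Thus $T$ is given by a $\theta$-H\"older function near each point, and hence on all of $M$. Now \eqref{eq:T} is the required formula for smooth $X$. It extends to $\mathcal{X}^1(M)$ by density.
\end{proof}

\section{Twin orbit segments and local perturbations}\label{sec:twin}

It remains to prove Theorem \ref{thm:meagre}. Center bunching plays no role here. Fix $f\in\PH^r_m(M)$, and let $\dist$, $\lambda$ and $\e_1$ be as in Lemma \ref{lem:classical}. Let $R\geq2$ be a Lipschitz constant of $f$. In this section constants do not depend on $n$, and the \emph{segment} of $x$ is the sequence $x,f(x),\dots,f^n(x)$.

\begin{lemma}\label{lem:return}
For all $q\geq1$ and $\delta>0$, the set $\{z:\dist(z,f^{-q}z)\leq\delta\}$ has volume at most $C\delta$, with $C$ independent of $q$.
\end{lemma}

\begin{proof}
If two points $z,z'$ of this set lie in one plaque, then
$$
\dist(z,z')\leq2\delta+\dist(f^{-q}z,f^{-q}z')\leq2\delta+\lambda\dist(z,z').
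$$
So $\dist(z,z')\leq2\delta/(1-\lambda)$, and item 3 of Lemma \ref{lem:classical} applies.
\end{proof}

\begin{lemma}\label{lem:pigeonhole}
There are $\e_0,\eta>0$ such that, for all large $n$, every Borel set $A$ with $m(A)\geq1/2$ contains two points $x,y$ satisfying
\begin{equation}\label{eq:twin}
\dist(x,y)\leq e^{-\eta n},\qquad\dist(f^nx,f^ny)\leq e^{-\eta n},
\end{equation}
and $\dist(f^jx,f^jy)>\e_0$ for some $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Take $\e_0<\e_1/(4R)$, and let
$$
B_n(x)=\{y:\ \dist(f^jx,f^jy)\leq\e_0\ \text{ for }0\leq j\leq n\}.
$$
Suppose that $y,y'\in B_n(x)$ lie in one plaque. If $f^jy$ and $f^jy'$ lie in one plaque and $j<n$, then their leaf distance is at most $4\e_0$, so their images again lie in one plaque. By induction this holds at time $n$, and hence $\dist(y,y')\leq2\e_0\lambda^n$. Therefore $m(B_n(x))\leq C\lambda^n$.

Choose $\eta>0$ with $e^{-2d\eta}>\lambda$. Partition $M$ into at most $Ce^{d\eta n}$ Borel cells of diameter at most $e^{-\eta n}$. For some pair of cells $Q,Q'$, the set $A'=A\cap Q\cap f^{-n}(Q')$ has volume at least $C^{-1}e^{-2d\eta n}$. For large $n$ this exceeds the volume of every $B_n(x)$. Take $x\in A'$ and $y\in A'\setminus B_n(x)$.
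\end{proof}

\begin{proposition}\label{prop:twin}
Let $n$ be large and $\rho=n^{-3}/(2R)$. There are two pairs $(x^1,y^1)$ and $(x^2,y^2)$ satisfying \eqref{eq:twin}, and times $0<i_1,i_2<n$, such that for $l=1,2$ the point $z^l=f^{i_l}(x^l)$ is at distance greater than $\rho$ from every other term of the four segments.
\end{proposition}

\begin{proof}
Let $\delta=n^{-3}$, and let $A$ be the set of $x$ such that $\dist(f^ix,f^jx)>\delta$ for all $0\leq i<j\leq n$. By Lemma \ref{lem:return}, $m(M\setminus A)\leq Cn^2\delta\to0$. Apply Lemma \ref{lem:pigeonhole} to $A$ to get $(x^1,y^1)$. The points whose segment comes within $\delta$ of the segment of $x^1$ or of $y^1$ have volume at most $Cn^2\delta^d\to0$. Remove them from $A$, and apply the lemma again to get $(x^2,y^2)$.

For large $n$ we have $e^{-\eta n}<\rho<\e_0$. Let $i_l$ be the first time $i$ with $\dist(f^ix^l,f^iy^l)>\rho$. Then $0<i_l<n$, and
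$$
\rho<\dist(z^l,f^{i_l}y^l)\leq R\rho=\delta/2 .
$$
Since $y^l\in A$, the other terms of the segment of $y^l$ are at distance greater than $\delta/2$ from $z^l$. By construction, all the remaining terms are at distance greater than $\delta$ from $z^l$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:meagre}}]
For $k\geq1$, let $\mathcal R_k$ be the set of $g\in\PH^r_m(M)$ for which
\begin{equation}\label{eq:Rk}
a\psi^s_g+b\psi^u_g=h\circ g-h+c
\end{equation}
holds with $a^2+b^2=1$, $c\in\RR$, and $h$ H\"older continuous with exponent $1/k$ and constant $k$. Then $\mathcal R=\bigcup_k\mathcal R_k$. Normalizing $h$ to vanish at a given point, we see from the Arzel\`a--Ascoli theorem that each $\mathcal R_k$ is closed. We show that it has empty interior. Suppose on the contrary that $\mathcal R_k$ contains a neighborhood of some $f$, and apply Proposition \ref{prop:twin} to $f$ with $n$ large.

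Let $\pi^s,\pi^c,\pi^u$ be the projections given by the splitting of $f$. Consider the trace-free endomorphisms
$$
S^1=\frac{\pi^s}{d_s}-\frac{\pi^c}{d_c}\quad\text{of }T_{z^1}M,\qquad\quad
S^2=\frac{\pi^u}{d_u}-\frac{\pi^c}{d_c}\quad\text{of }T_{z^2}M.
$$
For $l=1,2$ there is a divergence-free field $Z^l\in\mathcal{X}^\infty(M)$, supported in the $\rho$-ball around $z^l$, such that
$$
Z^l(z^l)=0,\qquad\nabla Z^l(z^l)=S^l,\qquad\|Z^l\|_{C^j}\leq C_j\rho^{-j}\quad\text{for all }j\geq0 .
$$
Indeed, take a chart from a fixed finite volume-preserving atlas, and translate it so that $z^l$ is the origin. The contraction of the linear field $S^l$ with the volume form is closed, so it equals ${\rm d}\Omega$ for a $(d-2)$-form $\Omega$ with quadratic coefficients. Multiply $\Omega$ by a bump function at a scale proportional to $\rho$, and let $Z^l$ be the field corresponding to the differential of the product.

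Define
$$
g=Z^1_{t_1}\circ Z^2_{t_2}\circ f,\qquad t_1,t_2\in\{-\tau,\tau\},\qquad\tau=e^{-\sqrt n},
$$
with signs to be chosen below. Since $\tau\rho^{-j}\to0$ for every $j$, the map $g$ tends to $f$ in $\Diff^r_m(M)$ as $n\to\infty$. So $g\in\mathcal R_k$ for large $n$. By Proposition \ref{prop:twin}, the four segments are also orbit segments of $g$. Along them $Dg$ agrees with $Df$, except that it is composed with $\exp(t_lS^l)$ on arrival at $z^l$. In particular, along them $Dg$ preserves the splitting of $f$.

Put $\Psi_g=(\psi^s_g,\psi^u_g)$, and define
$$
w_l(g)=\sum_{j=0}^{n-1}\big(\Psi_g(f^jx^l)-\Psi_g(f^jy^l)\big)\in\RR^2,\qquad l=1,2,
$$
and likewise $w_l(f)$. Let $e_1,e_2$ be the standard basis of $\RR^2$.

\begin{claim}\label{claim:w}
There is $\eta'>0$, independent of $n$, such that $w_l(g)=w_l(f)+t_le_l+O(e^{-\eta'n})$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Pi_x:E^u_g(x)\to E^u_f(x)$ be the restriction of $\pi^u$, and let $\zeta(x)=\log|\det\Pi_x|$. By Lemma \ref{lem:classical}, $\zeta$ is H\"older continuous with constants independent of $n$. If $x$ is one of the four initial points, then $Dg^n(x)$ preserves the splitting of $f$, so
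$$
\Pi_{f^nx}\circ Dg^n|_{E^u_g(x)}=Dg^n|_{E^u_f(x)}\circ\Pi_x .
$$
Taking determinants,
$$
\sum_{j=0}^{n-1}\psi^u_g(f^jx)=\log\big|\det Dg^n|_{E^u_f(x)}\big|+\zeta(x)-\zeta(f^nx).
$$
The first term on the right equals $\sum_{j<n}\psi^u_f(f^jx)+t_2$ if $x=x^2$, and $\sum_{j<n}\psi^u_f(f^jx)$ for the other three points. When we subtract the formulas for $x^l$ and $y^l$, the terms in $\zeta$ cancel up to an exponentially small error, by \eqref{eq:twin}. This proves the claim for the second coordinate. The first coordinate is treated in the same way, using $\pi^s$.
\end{proof}

Let $W$ be the $2\times2$ matrix with columns $w_1(f)+t_1e_1$ and $w_2(f)+t_2e_2$. Its determinant is $t_1t_2$ plus an affine function of $(t_1,t_2)$. So the mean of ${\rm sign}(t_1t_2)\det W$ over the four choices of signs is $\tau^2$. We choose the signs so that $|\det W|\geq\tau^2$. As $\|W\|\leq Cn$, every unit row vector $(a,b)$ satisfies
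$$
|(a,b)\,W|\geq\frac{|\det W|}{\|W\|}\geq\frac{e^{-2\sqrt n}}{Cn}.
$$

On the other hand, $g\in\mathcal R_k$; let $(a,b)$ be as in \eqref{eq:Rk}. Sum \eqref{eq:Rk} along the segments of $x^l$ and $y^l$, and subtract. The constant $c$ cancels, and \eqref{eq:twin} gives $|(a,b)\cdot w_l(g)|\leq Ce^{-\eta n/k}$. By Claim \ref{claim:w},
$$
|(a,b)\,W|\leq C\big(e^{-\eta n/k}+e^{-\eta'n}\big).
$$
The two estimates are incompatible for large $n$. So every $\mathcal R_k$ is nowhere dense, and $\mathcal R$ is meagre.
\end{proof}

\begin{thebibliography}{BMVW}

\bibitem[AVW]{AVW} A.~Avila, M.~Viana and A.~Wilkinson, Absolute continuity, Lyapunov exponents, and rigidity II: systems with compact center leaves, \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem[BB]{BB} A.~Baraviera and C.~Bonatti, Removing zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 23 (2003), 1655--1670.

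\bibitem[BMVW]{BMVW} C.~Bonatti, C.~Matheus, M.~Viana and A.~Wilkinson, Abundance of stable ergodicity, \emph{Comment. Math. Helv.} 79 (2004), 753--757.

\bibitem[BP]{BP} M.~Brin and Ya.~Pesin, Partially hyperbolic dynamical systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974), 170--212.

\bibitem[BW]{BW} K.~Burns and A.~Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010), 451--489.

\bibitem[Di]{Di} Ph.~Didier, Stability of accessibility, \emph{Ergodic Theory Dynam. Systems} 23 (2003), 1717--1731.

\bibitem[Do]{Do} D.~Dolgopyat, On differentiability of SRB states for partially hyperbolic systems, \emph{Invent. Math.} 155 (2004), 389--449.

\bibitem[GS]{GS} S.~Gan and Y.~Shi, $C^r$-Closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle, arXiv:2004.06855.

\bibitem[GT]{GT} A.~Gogolev and A.~Tahzibi, Center Lyapunov exponents in partially hyperbolic dynamics, arXiv:1310.1985.

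\bibitem[Go]{Go} N.~Gourmelon, Adapted metrics for dominated splittings, \emph{Ergodic Theory Dynam. Systems} 27 (2007), 1839--1849.

\bibitem[HHU]{HHU} F.~Rodriguez Hertz, J.~Rodriguez Hertz and R.~Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Invent. Math.} 172 (2008), 353--381.

\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Ma]{Ma} K.~Marin, $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms, arXiv:1510.06300.

\bibitem[Pe]{Pe} Ya.~Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977), no.~4, 55--114.

\bibitem[PT]{PT} G.~Ponce and A.~Tahzibi, Central Lyapunov exponent of partially hyperbolic diffeomorphisms of $\mathbb{T}^3$, \emph{Proc. Amer. Math. Soc.} 142 (2014), 3193--3205.

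\bibitem[R1]{R1} D.~Ruelle, Differentiation of SRB states, \emph{Comm. Math. Phys.} 187 (1997), 227--241.

\bibitem[R2]{R2} D.~Ruelle, Perturbation theory for Lyapunov exponents of a toral map: extension of a result of Shub and Wilkinson, \emph{Israel J. Math.} 134 (2003), 345--361.

\bibitem[SVV]{SVV} R.~Saghin, P.~Valenzuela-Henr\'iquez and C.~V\'asquez, Regularity with respect to the parameter of Lyapunov exponents for diffeomorphisms with dominated splitting, arXiv:2002.08459.

\bibitem[SW]{SW} M.~Shub and A.~Wilkinson, Pathological foliations and removable zero exponents, \emph{Invent. Math.} 139 (2000), 495--508.

\bibitem[Y]{Y} J.~Yang, Geometrical and measure-theoretic structures of maps with mostly expanding center, arXiv:1904.10880.

\end{thebibliography}

\end{document}
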